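\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Area comparison under a mean curvature bound]{Sharp area comparison theorems for three-dimensional domains with mean curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mean curvature is often viewed as the boundary counterpart of scalar curvature. We prove the counterparts in $\RR^3$ of Bray's isoperimetric comparison and of the Marques--Neves area bound. If a convex body has boundary mean curvature at least $2$, then its isoperimetric profile lies below that of the unit ball up to half the volume of the ball, and equality at one volume characterizes the ball. Every bounded domain with boundary mean curvature at least $2$, convex or not, contains an embedded free boundary minimal disk of area at most $\pi$. Both results come from a sharp inequality for free boundary disks of constant mean curvature and index at most one.
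\end{abstract}

\maketitle

\section{Introduction}

Positive curvature makes a space easy to cut. For \textit{Ricci} curvature, sharp forms of this principle follow from the comparison of distance spheres. For \textit{scalar} curvature, distance spheres are not controlled, and the known sharp statements in dimension three use variational surfaces. Bray's differential inequality \cite{Bray} shows that a closed three-manifold with positive Ricci curvature and $R\ge 6$ has isoperimetric profile at most that of the unit sphere, up to half the volume of the sphere. Marques--Neves \cite{MN} used Ricci flow to show that every metric on $S^3$ with $R\ge6$ contains an embedded minimal sphere of area at most $4\pi$.

Gromov \cite{Gromov} has emphasized that theorems about scalar curvature should have counterparts for the \textit{mean} curvature of the boundary of a Euclidean domain. Throughout, $\Omega\subset\RR^3$ is a bounded connected open set with smooth boundary. We write $\II$ for the second fundamental form of $\partial\Omega$ and $\Hb=\tr\II$ for its mean curvature. The unit ball $B$ has $\Hb=2$.

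\begin{defi}
The isoperimetric profile of $\Omega$ is
\[I_\Omega(v)=\inf\{\operatorname{Per}(E;\Omega):E\subset\Omega,\ |E|=v\},\qquad 0<v<|\Omega|,\]
where $\operatorname{Per}(E;\Omega)$ is the area of the part of the boundary of $E$ lying inside $\Omega$.
\end{defi}

The minimizers in $B$ are bounded by spherical caps orthogonal to $\partial B$, or by equatorial disks \cite{BS}. In particular, $I_B$ increases on $(0,2\pi/3]$ to the value $\pi$. The two theorems above lead to the following problem.

\begin{ques}\label{question}
Suppose $\Hb\ge2$. If $\Omega$ is convex, is $I_\Omega\le I_B$ on $(0,2\pi/3]$? In general, does $\Omega$ contain a free boundary minimal disk of area at most $\pi$?
\end{ques}

We answer both parts affirmatively.

\begin{theo}\label{theorem.comparison}
Let $\Omega\subset\RR^3$ be convex with $\Hb\ge2$. Then $I_\Omega(v)\le\pi$ for every $v\in(0,|\Omega|)$. If in addition $v\le 2\pi/3$, then
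\begin{equation}\label{comparison}
I_\Omega(v)\le I_B(v).
\end{equation}
\end{theo}

\begin{theo}\label{theorem.rigidity}
In Theorem \ref{theorem.comparison}, if equality holds in \eqref{comparison} for one value of $v$, then $\Omega$ is a unit ball.
\end{theo}

\begin{theo}\label{theorem.minimal}
Every $\Omega\subset\RR^3$ with $\Hb\ge2$ contains a properly embedded free boundary minimal disk $\Sigma$ with
\[|\partial\Sigma|\le2\pi,\qquad |\Sigma|\le\pi.\]
\end{theo}

Both constants in Theorem \ref{theorem.minimal} are sharp, since the free boundary minimal disks in $B$ are equatorial \cite{Nitsche}. Note that $\Hb\ge2$ bounds neither the diameter nor the volume, even for convex bodies.

The closest earlier results are the following. For \textit{stable} free boundary minimal surfaces, a sharp estimate in terms of $\Hb$ is due to Ambrozio \cite{Ambrozio}. It is modeled on a cylinder rather than a ball, and a strictly convex body contains no such surface. For surfaces of index one, Mendes \cite{Mendes} and Mazet--Mendes \cite{MM} obtained the length bound $2\pi$ for disks in three-manifolds of nonnegative Ricci curvature, under the assumption that \textit{both} principal curvatures of the boundary are at least $1$. Under the same assumptions, the recent paper \cite{LG} bounds the volume-normalized profile from below by that of $B$. Fall \cite{Fall} determined how $\max\Hb$ governs $I_\Omega(v)$ as $v\to0$. We know of no earlier sharp upper bound for the profile at all the volumes in \eqref{comparison} that is in terms of mean curvature.

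There is a related conjecture that we do \textit{not} settle. The convex body isoperimetric conjecture asserts \eqref{comparison} with the hypothesis $\Hb\ge2$ replaced by $|\Omega|=|B|$; see \cite{EFKNT,WW} for results in the plane. Theorem \ref{theorem.comparison} is the curvature-normalized version of that statement in $\RR^3$. It gives the volume-normalized one only for bodies of volume $|B|$ that also satisfy $\Hb\ge2$.

Our main tool is a scale invariant estimate, which needs no assumption on the curvature of $\partial\Omega$.

\begin{theo}\label{theorem.index}
Let $\Sigma$ be an immersed free boundary disk in $\Omega\subset\RR^3$, with constant mean curvature $h$ and index at most one. Then
\begin{equation}\label{index.estimate}
\int_{\partial\Sigma}\Hb+\frac{h^2}{2}|\Sigma|\le4\pi.
\end{equation}
\end{theo}

Equality holds for every orthogonal cap and equatorial disk in a ball.

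Let us describe the proofs. Write $A$ for the second fundamental form of $\Sigma$, $N$ for its unit normal and $k_g$ for the geodesic curvature of $\partial\Sigma$. Along the boundary, $\Hb=k_g+\II(N,N)$. The Gauss--Bonnet formula computes the integral of $k_g$, at the price of a term $\frac12\int_\Sigma|A|^2$ with the wrong sign. The conformal test functions of Szeg\H{o} and Weinstock \cite{Szego,Weinstock} bound the integral of $\II(N,N)$ by $2\pi$, which does not absorb this term. In Section 2 we multiply them by an explicit factor built from the distribution of $|A|^2$, and gain exactly $\frac12\int_\Sigma|A|^2$. This proves Theorems \ref{theorem.index} and \ref{theorem.minimal}. The combination of conformal transplantation with Bol's inequality goes back to Bandle \cite{Bandle}. Radial test functions that depend on the choice of center appear in the work of Provenzano--Savo \cite{PS} on Neumann eigenvalues.

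Section 3 contains the proof of Theorem \ref{theorem.comparison}, by the method of differential inequalities for the profile \cite{BP,Bray,SZ}. We do not need to know that isoperimetric surfaces are disks. Where they are, \eqref{index.estimate} gives a sharp first order inequality for $I_\Omega$. Where they are not, the Gauss--Bonnet formula gives a second order inequality that is strong enough to preserve the first one. Theorem \ref{theorem.rigidity} is proved in Section 4. The appendix contains an isoperimetric inequality for surfaces of arbitrary topology.

\section{Disks of index at most one}

\subsection{Preliminaries}
Let $X$ be the outward unit normal of $\partial\Omega$, so that $\II(Y,Z)=\langle D_YX,Z\rangle$. A compact two-sided surface $\Sigma$ immersed in $\overline\Omega$ has \textit{free boundary} if $\partial\Sigma\subset\partial\Omega$ and its outward conormal $\nu$ equals $X$. We put $A(Y,Z)=\langle D_YN,Z\rangle$ and $h=\tr A$, and we always assume that $h$ is constant. The Gauss curvature of $\Sigma$ is $K=\frac12(h^2-|A|^2)$.

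If $T$ is the unit tangent of $\partial\Sigma$, then $k_g=\langle D_T\nu,T\rangle=\II(T,T)$. The vectors $T,N$ form an orthonormal basis of $T\partial\Omega$. Hence
\begin{equation}\label{boundary.identity}
\Hb=k_g+\II(N,N)\quad\text{on }\partial\Sigma.
\end{equation}
The Gauss--Bonnet formula reads
\begin{equation}\label{gauss.bonnet}
\int_{\partial\Sigma}k_g=2\pi\chi(\Sigma)-\frac{h^2}2|\Sigma|+\frac12\int_\Sigma|A|^2.
\end{equation}
The second variation form (see \cite{RV}) is
\[Q(f)=\int_\Sigma\left(|\nabla f|^2-|A|^2f^2\right)-\int_{\partial\Sigma}\II(N,N)f^2.\]
The \textit{index} of $\Sigma$ is the largest dimension of a subspace of $C^\infty(\Sigma)$ on which $Q$ is negative definite. Suppose $\Sigma$ is connected and has index at most one, and let $\psi>0$ be the first eigenfunction of $Q$ in $L^2(\Sigma)$. Then
\begin{equation}\label{orthogonality}
Q(f)\ge0\quad\text{for all }f\in H^1(\Sigma)\text{ with }\int_\Sigma f\psi=0.
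\end{equation}

We use the following classical inequality twice.

\begin{theo}[Bol; see \cite{Bandle}]\label{bol}
Suppose a smooth metric on a closed disk has Gauss curvature at most $\kappa$, area $a$ and boundary length $\ell$. Then $\ell^2\ge a(4\pi-\kappa a)$.
\end{theo}

\subsection{The distribution of curvature}
Let $\Sigma$ be a disk. Identify it conformally with the closed unit disk $\overline D\subset\mathbf C$, and write its metric as $\lambda|dz|^2$, with $\lambda$ smooth and positive on $\overline D$. For $p\in D$ and $t\le0$, define
\[\phi_p(z)=\frac{z-p}{1-\bar pz},\qquad \alpha_p(t)=\frac1{4\pi}\int_{\{|\phi_p|<e^t\}}|A|^2,\]
where the integral is taken with respect to the area of $\Sigma$.

\begin{lemm}\label{lemma.growth}
For all $p$ and $t$, we have $\alpha_p'\ge\alpha_p(2-\alpha_p)$.
\end{lemm}

\begin{proof}
Put $\rho=\frac12|A|^2\lambda$. The possibly degenerate metric $\rho|dz|^2$ has curvature at most $1$, by an observation that goes back to Barbosa--do Carmo and Ruchert \cite{BdC,Ruchert}. We prove a regularized form of this fact.

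Let $A_{ij}$ be the components of $A$ in the coordinate $z$. By the Codazzi equations, $\Phi=\frac12(A_{11}-A_{22})-iA_{12}$ is holomorphic. The principal curvatures are $h/2\pm|\Phi|/\lambda$. For $\ep>0$, let
\[\rho_\ep=P+R,\qquad P=\frac{h^2}4\lambda,\qquad R=\frac{|\Phi|^2+\ep}{\lambda}.\]
Then $\rho_\ep=\rho+\ep/\lambda$ is smooth and positive. With $\Delta_0$ the flat Laplacian, $\Delta_0\log\lambda=-2K\lambda$, and $\log(|\Phi|^2+\ep)$ is subharmonic. Thus $\Delta_0\log R\ge2K\lambda$. If $h\ne0$, then $\Delta_0\log P=-2K\lambda$, and the convexity of $(x,y)\mapsto\log(e^x+e^y)$ gives
\[\Delta_0\log\rho_\ep\ge\frac{P\,\Delta_0\log P+R\,\Delta_0\log R}{P+R}.\]
Whether or not $h=0$, we obtain $\Delta_0\log\rho_\ep\ge-2|K|\lambda\ge-2\rho_\ep$. So $\rho_\ep|dz|^2$ has curvature at most $1$.

Use the coordinates $\phi_p=e^{t+i\theta}$, and write this metric as $w(t,\theta)(dt^2+d\theta^2)$. Let $2\pi\alpha(t)$ and $\ell(t)$ be the area and the boundary length of $\{|\phi_p|\le e^t\}$ in it. By Theorem \ref{bol} and the Cauchy--Schwarz inequality,
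\[4\pi^2\alpha(2-\alpha)\le\ell^2=\Big(\int_0^{2\pi}\sqrt w\,d\theta\Big)^2\le2\pi\int_0^{2\pi}w\,d\theta=4\pi^2\alpha'.\]
As $\ep\to0$, we have $\alpha\to\alpha_p$ and $\alpha'\to\alpha_p'$.
\end{proof}

\subsection{Test functions}
Define $F_p:\Sigma\to\mathbf C$ by
\[F_p=\phi_p\,\exp\Big(\int_{\log|\phi_p|}^0\alpha_p(t)\,dt\Big).\]
Then $|F_p|=1$ on $\partial\Sigma$. The set $\{|\phi_p|<r\}$ is a Euclidean disk of radius
\begin{equation}\label{radius}
\frac{r(1-|p|^2)}{1-r^2|p|^2}\le r.
\end{equation}
Since $\rho$ is bounded, $\alpha_p(t)\le Ce^{2t}$ with $C$ independent of $p$. It follows that each $F_p$ is Lipschitz, and that $|F_p|$ is bounded independently of $p$.

\begin{lemm}\label{lemma.energy}
For every $p\in D$,
\[\int_\Sigma\left(|\nabla F_p|^2-|A|^2|F_p|^2\right)\le2\pi-\frac12\int_\Sigma|A|^2.\]
\end{lemm}

\begin{proof}
Write $\alpha=\alpha_p$. In the coordinates $\phi_p=e^{t+i\theta}$, we have $F_p=f(t)e^{i\theta}$, where
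\[f'=(1-\alpha)f,\qquad f(0)=1,\qquad f=O(e^t)\text{ as }t\to-\infty.\]
By the conformal invariance of the Dirichlet integral, the left side of the inequality equals
\[2\pi\int_{-\infty}^0f^2\left((1-\alpha)^2+1-2\alpha'\right)dt.\]
The integrand can be written as
\[\left(f^2(1-\alpha)\right)'+f^2\left(\alpha(2-\alpha)-\alpha'\right).\]
The second term is nonpositive by Lemma \ref{lemma.growth}. The first contributes $2\pi(1-\alpha(0))=2\pi-\frac12\int_\Sigma|A|^2$.
\end{proof}

\begin{lemm}\label{lemma.balance}
Let $\psi$ be a positive continuous function on $\Sigma$. There is $p\in D$ with $\int_\Sigma F_p\psi=0$.
\end{lemm}

\begin{proof}
By dominated convergence, $m(p)=\int_\Sigma F_p\psi$ is continuous on $D$. Let $p\to p_0\in\partial D$. By \eqref{radius}, $\alpha_p(t)\to0$ for each $t<0$, and therefore $\int_{-\infty}^0\alpha_p\to0$. Also $\phi_p(z)\to-p_0$ for each $z\in D$. Thus $F_p\to-p_0$ pointwise and boundedly. So $m$ extends continuously to $\overline D$, with $m(p_0)=-p_0\int_\Sigma\psi$ on $\partial D$. This boundary map has winding number one about the origin. Hence $m$ vanishes somewhere in $D$.
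\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem.index}]
Take $\psi$ as in \eqref{orthogonality} and $p$ as in Lemma \ref{lemma.balance}. Then $Q(\operatorname{Re}F_p)+Q(\operatorname{Im}F_p)\ge0$. Since $|F_p|=1$ on $\partial\Sigma$, Lemma \ref{lemma.energy} yields
\[\int_{\partial\Sigma}\II(N,N)\le2\pi-\frac12\int_\Sigma|A|^2.\]
Add \eqref{gauss.bonnet} with $\chi(\Sigma)=1$, and use \eqref{boundary.identity}. The integrals of $|A|^2$ cancel, and \eqref{index.estimate} follows.
\end{proof}

\subsection{Area estimates}
For $s\in(0,1]$, consider the orthogonal cap in $B$ whose boundary circle has radius $s$; for $s=1$ it is an equatorial disk. Its area and mean curvature are
\begin{equation}\label{model}
a_0(s)=\frac{2\pi s^2}{1+s},\qquad h_0(s)=\frac{2\sqrt{1-s^2}}{s}.
\end{equation}
The function $a_0$ increases from $0$ to $\pi$, and $h_0$ decreases from $\infty$ to $0$.

\begin{coro}\label{corollary.area}
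In Theorem \ref{theorem.index}, suppose $\Hb\ge2$, and define $s\in(0,1]$ by $|h|=h_0(s)$. Then $|\partial\Sigma|\le2\pi$ and $|\Sigma|\le a_0(s)$.
\end{coro}

\begin{proof}
Let $a=|\Sigma|$, $\ell=|\partial\Sigma|$ and $\kappa=h^2/4=s^{-2}-1$. Then $K\le\kappa$. Theorems \ref{theorem.index} and \ref{bol} give
\[0<\ell\le2\pi-\kappa a,\qquad \ell^2\ge a(4\pi-\kappa a).\]
If $h=0$, this says that $4\pi a\le\ell^2\le4\pi^2$. If $h\ne0$, then
\[4\pi^2-(2\pi-\kappa a)^2=\kappa a(4\pi-\kappa a)\le\kappa(2\pi-\kappa a)^2.\]
Therefore $2\pi-\kappa a\ge2\pi s$, that is, $a\le2\pi(1-s)/\kappa=a_0(s)$.
\end{proof}

To deduce Theorem \ref{theorem.minimal}, we quote two existence results. In both, $M$ is a compact orientable three-manifold with strictly mean convex boundary.

\begin{enumerate}
\item (Meeks--Yau \cite{MY1,MY2}.) Suppose $\pi_1(\partial M)\to\pi_1(M)$ is not injective. Among disks in $M$ whose boundary is an essential loop in $\partial M$, there is one of least area. It is a properly embedded free boundary minimal disk.
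\item (Simon--Smith min-max theory with free boundary, with the index bound of Franz \cite{Franz} and the topological bound of Franz--Schulz \cite{FS}.) Suppose a one-parameter sweepout of $M$ has positive width and end slices of zero area. Then $M$ contains a nonempty properly embedded free boundary minimal surface of index at most one, whose first Betti number is at most the largest first Betti number of the smooth slices.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{theorem.minimal}]
A compact orientable three-manifold with nonnegative Ricci curvature and nonempty strictly mean convex boundary is a handlebody \cite{MSY}. This applies to $\overline\Omega$. If its genus is positive, (1) gives a free boundary minimal disk of index zero.

Otherwise $\overline\Omega$ is diffeomorphic to $\overline B$. Sweep it out by the images of parallel flat disks. The width is positive by the relative isoperimetric inequality. The surface given by (2) has first Betti number zero, and it has no closed component because it is minimal in $\RR^3$. So each component is a disk of index at most one.

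In both cases, apply Corollary \ref{corollary.area} with $h=0$.
\end{proof}

\section{Comparison of isoperimetric profiles}

In this section and the next, $\Omega$ is convex, $\Hb\ge2$, and $I=I_\Omega$.

\subsection{Isoperimetric surfaces}
We use the following standard facts for smooth convex bodies in $\RR^3$; see \cite{Gruter,SZ,BR}.

The function $I$ is positive and concave, and $I(v)=I(|\Omega|-v)$. For every $v$ there is a minimizer $E$. The closure $\Sigma$ of $\partial E\cap\Omega$ is a smooth embedded free boundary surface, with constant mean curvature $h$ with respect to the normal pointing out of $E$. It satisfies $Q(f)\ge0$ whenever $\int_\Sigma f=0$, so its index is at most one. Deforming $\Sigma$ with initial normal speed one gives a smooth function $J\ge I$, defined near $v$, such that
\begin{equation}\label{support}
J(v)=I(v)=|\Sigma|,\qquad J'(v)=h,\qquad J''(v)=\frac{Q(1)}{|\Sigma|^2}.
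\end{equation}

\begin{lemm}\label{lemma.basic}
We have $I(v)^3\le18\pi v^2$ for all $v$. If $h\ne0$, then $\Sigma$ is connected and has nonempty boundary.
\end{lemm}

\begin{proof}
Fix $q\in\partial\Omega$, and choose $r$ with $|\Omega\cap B_r(q)|=v$. Let $a$ be the area of $\Omega\cap\partial B_r(q)$. By convexity, $a\le2\pi r^2$, and $\Omega$ contains the cone from $q$ over this surface. So $v\ge ra/3$, and $I(v)^3\le a^3\le18\pi v^2$.

If $\Sigma$ were disconnected, it would carry a nonzero locally constant function $f$ of mean zero. Since $\II\ge0$ and $|A|^2\ge h^2/2>0$, we would have $Q(f)<0$. If $\Sigma$ were closed, it would enclose a volume $w\in\{v,|\Omega|-v\}$. The Euclidean isoperimetric inequality would then give $I(w)^3=|\Sigma|^3\ge36\pi w^2$, contradicting the first part.
\end{proof}

Define $Y:(0,\infty)\to[0,\infty)$ by
\[Y(a_0(s))=h_0(s)^2\quad(0<s\le1),\qquad Y(a)=0\quad(a\ge\pi).\]
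This function is nonincreasing and locally Lipschitz, and $(I_B')^2=Y(I_B)$ on $(0,2\pi/3)$. For $a=a_0(s)<\pi$, a direct calculation from \eqref{model} gives
\begin{equation}\label{model.identities}
aY(a)=8\pi(1-s),\qquad a^2Y'(a)=-\frac{16\pi}{2+s}\ge-8\pi.
\end{equation}

The next lemma describes an isoperimetric surface whose mean curvature exceeds that of the model with the same area.

\begin{lemm}\label{lemma.dichotomy}
Let $\Sigma$ be an isoperimetric surface of area $a$, and suppose $h^2>Y(a)$. Then $-Q(1)\ge h^2a$. If $a<\pi$, then also $-Q(1)\ge4\pi$.
\end{lemm}

\begin{proof}
By Lemma \ref{lemma.basic}, $\Sigma$ is connected and its boundary has length $\ell>0$. If $\Sigma$ were a disk, Corollary \ref{corollary.area} and the monotonicity of $Y$ would give $Y(a)\ge h^2$. Hence $\chi(\Sigma)\le0$. Since $k_g\ge0$ by convexity, \eqref{gauss.bonnet} and \eqref{boundary.identity} yield
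\begin{equation}\label{second.order}
\begin{split}
-Q(1)&=\int_\Sigma|A|^2+\int_{\partial\Sigma}\II(N,N)\\
&\ge h^2a+\int_{\partial\Sigma}\left(2k_g+\II(N,N)\right)\ge h^2a+2\ell.
\end{split}
\end{equation}
This proves the first claim.

Now let $a=a_0(s)<\pi$, and define $\sigma$ by $h^2a=8\pi(1-\sigma)$. By \eqref{model.identities}, $\sigma<s$. If $\sigma\le0$, the second claim follows from the first. If $\sigma>0$, then $a\ge\pi s^2\ge\pi\sigma^2$, and Lemma \ref{lemma.appendix} gives
\[\ell^2\ge a\left(4\pi-\tfrac12h^2a\right)=4\pi\sigma a\ge4\pi^2\sigma^3\ge4\pi^2\sigma^4.\]
Thus $h^2a+2\ell\ge8\pi(1-\sigma)+4\pi\sigma^2=4\pi+4\pi(1-\sigma)^2$, and we conclude by \eqref{second.order}.
\end{proof}

\subsection{The differential inequality}
Let $\eta$ be the right derivative of $I$. It is nonincreasing and right continuous. Put
\[v_*=\sup\{v:\eta(v)>0\}\in(0,|\Omega|/2].\]
Then $I$ is strictly increasing on $(0,v_*]$ and attains its maximum at $v_*$. We shall use the elementary fact that if $G$ is the sum of a nonincreasing function and a locally Lipschitz function, then
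\begin{equation}\label{ftc}
G(v_2)-G(v_1)\le\int_{v_1}^{v_2}G'\quad\text{for }v_1<v_2.
\end{equation}

\begin{prop}\label{proposition.ode}
On $(0,v_*)$ we have $\eta^2\le Y(I)$.
\end{prop}

\begin{proof}
Let $G=\eta^2-Y(I)$ on $(0,v_*)$. It satisfies \eqref{ftc}, it is right continuous, and $G(v^-)\ge G(v)$.

Let $v$ be a point where $G(v)>0$, $I(v)\ne\pi$ and $\eta$ is differentiable. Almost every point of $\{G>0\}$ is of this kind. The function $I$ has a second order Taylor expansion at $v$. Comparing it with $J$ in \eqref{support}, we find that $h=\eta(v)$ and $\eta'(v)\le Q(1)/I(v)^2$. Lemma \ref{lemma.dichotomy} therefore gives, at $v$,
\begin{equation}\label{two.bounds}
\eta'\le-\frac{\eta^2}{I},\qquad\text{and}\qquad\eta'\le-\frac{4\pi}{I^2}\quad\text{if }I<\pi.
\end{equation}
It follows that
\[G'=\eta\left(2\eta'-Y'(I)\right)\le0\quad\text{almost everywhere on }\{G>0\}.\]
Here we use \eqref{model.identities} if $I<\pi$, and $Y'=0$ if $I>\pi$.

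Suppose that $G(v_1)>0$ for some $v_1$. Let $v_0$ be the infimum of those $v>0$ such that $G>0$ on $[v,v_1]$. Then $v_0<v_1$, because $G(v_1^-)>0$. By \eqref{ftc}, $G\ge G(v_1)$ on $(v_0,v_1]$. If $v_0>0$, right continuity gives $G(v_0^-)\ge G(v_0)\ge G(v_1)>0$, which contradicts the choice of $v_0$. Hence $G>0$ on all of $(0,v_1]$.

The first inequality in \eqref{two.bounds} now holds almost everywhere on $(0,v_1]$. Applying \eqref{ftc} to $\log\eta+\log I$, we see that $\eta I\ge\eta(v_1)I(v_1)>0$ on this interval. On the other hand, concavity and Lemma \ref{lemma.basic} give
\[\eta(v)I(v)\le\frac{I(v)^2}v\le(18\pi)^{2/3}v^{1/3}\to0\quad\text{as }v\to0.\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem.comparison}]
By Proposition \ref{proposition.ode}, $Y(I)>0$ on $(0,v_*)$. So $I<\pi$ there, and $\max I=I(v_*)\le\pi$.

Let $V:(0,\pi]\to(0,2\pi/3]$ be the inverse of $I_B$. Then $V'=Y^{-1/2}$ on $(0,\pi)$. The function
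\begin{equation}\label{deficit}
\delta(v)=v-V(I(v))
\end{equation}
is continuous on $(0,v_*]$ and locally Lipschitz on $(0,v_*)$, and it tends to $0$ as $v\to0$. By Proposition \ref{proposition.ode}, $\delta'\ge0$ almost everywhere on $(0,v_*)$. On $[v_*,|\Omega|)$ the profile is nonincreasing, so $\delta$ is increasing there. Thus $\delta$ is nonnegative and nondecreasing on $(0,|\Omega|)$. For $v\le2\pi/3$, the inequality $\delta(v)\ge0$ is \eqref{comparison}.
\end{proof}

\section{Rigidity}

The monotonicity of $\delta$ reduces the equality case to small volumes. There we need only the elementary upper bound in the expansion of \cite{Fall}.

\begin{proof}[Proof of Theorem \ref{theorem.rigidity}]
Suppose $I(v_1)=I_B(v_1)$ with $v_1\le2\pi/3$. The function $\delta$ in \eqref{deficit} is nonnegative and nondecreasing, and it vanishes at $v_1$. Hence $I=I_B$ on $(0,v_1]$.

Fix $q\in\partial\Omega$. Near $q$, the boundary is a graph over its tangent plane, with height $\frac12\II_q(x,x)+O(|x|^3)$ in the inward direction. So the curve $\partial\Omega\cap\partial B_r(q)$ has height $\frac14\Hb(q)r^2+O(r^3)$ when averaged over the polar angle. This gives the first formula below, and the second follows by integration:
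\begin{align*}
|\Omega\cap\partial B_r(q)|&=2\pi r^2-\frac\pi2\Hb(q)r^3+O(r^4),\\
|\Omega\cap B_r(q)|&=\frac{2\pi}3r^3-\frac\pi8\Hb(q)r^4+O(r^5).
\end{align*}
Eliminating $r$, we obtain
\[I(v)\le(18\pi)^{1/3}v^{2/3}-\frac38\Hb(q)v+O(v^{4/3}).\]

By \eqref{model}, the model cap has area $2\pi s^2-2\pi s^3+O(s^4)$, and it cuts off the volume $\int_0^sa_0'/h_0=\frac{2\pi}3s^3-\frac{3\pi}4s^4+O(s^5)$. Therefore
\[I_B(v)=(18\pi)^{1/3}v^{2/3}-\frac34v+O(v^{4/3}).\]
Comparing the two expansions gives $\Hb(q)\le2$. Since $q$ was arbitrary, $\Hb\equiv2$. A closed embedded surface of constant mean curvature in $\RR^3$ is a round sphere \cite{Alexandrov}. So $\Omega$ is a unit ball.
\end{proof}

\appendix
\section{}

Bol's inequality applies only to disks. In Lemma \ref{lemma.dichotomy} we used the following substitute. The proof is Brendle's argument \cite{Brendle} in its simplest case, with a constant right side in the Neumann problem and a weight on the target ball as in Brendle--Eichmair \cite{BE}.

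\begin{lemm}\label{lemma.appendix}
Let $\Sigma$ be a compact connected two-sided surface immersed in $\RR^3$, with constant mean curvature $h$, area $a$ and boundary length $\ell>0$. Then
\[\ell^2\ge4\pi a-\tfrac12h^2a^2.\]
\end{lemm}

\begin{proof}
Put $c=\ell/a$, and solve $\Delta u=c$ on $\Sigma$ with $\partial_\nu u=1$ on $\partial\Sigma$. Define $\Psi:\Sigma\times\RR\to\RR^3$ by $\Psi(x,y)=\nabla u(x)+yN(x)$. Its Jacobian determinant is $\det(\nabla^2u+yA)$. Let
\[S=\{(x,y):|\nabla u|^2+y^2<1,\ \nabla^2u+yA\ge0\}.\]

For $\xi\in B$, the function $u-\langle\xi,x\rangle$ has positive outward derivative on $\partial\Sigma$. So it attains its minimum at an interior point. At that point $\xi=\nabla u+yN$ with $y=\langle\xi,N\rangle$, and the Hessian $\nabla^2u+yA$ is nonnegative. Thus $\Psi(S)=B$.

On $S$, the Jacobian lies between $0$ and $(c+hy)^2/4$. Let $b=\sqrt{1-|\nabla u|^2}$ where $|\nabla u|<1$. By the area formula,
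\begin{align*}
\pi^2=\int_B\frac{d\xi}{\sqrt{1-|\xi|^2}}&\le\int_{\{|\nabla u|<1\}}\int_{-b}^b\frac{(c+hy)^2}{4\sqrt{b^2-y^2}}\,dy\\
&=\frac\pi4\int_{\{|\nabla u|<1\}}\Big(c^2+\frac{h^2b^2}2\Big)\le\frac{\pi a}4\Big(c^2+\frac{h^2}2\Big).
\end{align*}
Multiplying by $4a/\pi$ gives the claim.
\end{proof}

\end{document}
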